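\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ula}{{\underline{\lambda}}}
\newcommand{\bim}{\mathfrak{B}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lo}{\otimes^{L}}
\newcommand{\HP}{\mathit{HP}}
\newcommand{\kh}{\mathit{kh}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Reduced Webster Homology and the Unknot]{On the Reduced Webster Homology and the Detection of the Unknot}
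\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Webster categorified the Reshetikhin-Turaev invariant for every simple complex Lie algebra $\g$ and every dominant weight $\lambda$. We study the reduced version of his homology in three steps.

We begin by showing, with a categorified state sum, that the reduced homology of a knot is finite dimensional for all $\g$ and $\lambda$.

Next, we prove two rank inequalities. One splits the color $\lambda$ into a sum and unfolds the Dynkin diagram. The other passes to a Levi subalgebra, as the Jaeger Formula does for polynomials.

Together, these bound the dimension from below by a power of the dimension of the reduced Khovanov homology. So the reduced Webster homology detects the unknot for every $\g$ and every $\lambda\neq0$, and on a non-trivial knot it grows at least exponentially in $\lambda$. This covers the $\mathfrak{so}(N)$ and $\mathfrak{sp}(2N)$ Kauffman polynomials and all the exceptional types.
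\end{abstract}

\maketitle

\tableofcontents

\section{The Finiteness of the Reduced Webster Homology}\label{sec-finite}

\subsection{The reduced Webster homology}
We work over $\C$. Modules are right modules unless otherwise specified. Let $\g$ be a simple Lie algebra with simple roots $\alpha_i$ and fundamental weights $\omega_i$, $i\in I$. Denote by $Q_+$ the set of sums of simple roots. Set $d_i=(\alpha_i,\alpha_i)/2$, normalized so that $\min d_i=1$, and set $r=\max d_i$. For a dominant weight $\lambda=\sum\lambda^i\omega_i$, denote by $V_\lambda$ the irreducible representation with highest weight vector $v_\lambda$, and by $\lambda^*$ the highest weight of its dual. We write $|\lambda|=\sum\lambda^i$.

Webster \cite{Web1} associates a finite dimensional graded algebra $T^\ula$ to each sequence $\ula=(\lambda_1,\dots,\lambda_\ell)$ of dominant weights. To each colored framed oriented tangle he associates a functor between derived categories of these algebras. This functor depends only on the isotopy class of the tangle and lifts the Reshetikhin-Turaev operator. A change of framing only shifts the gradings. If $\ell=1$, then $T^\lambda=\bigoplus_{\nu\in Q_+}T^\lambda_\nu$, where $T^\lambda_\nu$ corresponds to the weight $\lambda-\nu$ and $T^\lambda_0=\C$.

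\begin{definition}
Cut a knot $K$ open at one point and color it by $\lambda$. The functor of this tangle preserves weights. So it sends the module $T^\lambda_0=\C$ to a bounded above complex of graded vector spaces. The homology $\overline{H}_{\g,\lambda}(K)$ of this complex is the reduced Webster homology of $K$. We denote its total dimension by $h_{\g,\lambda}(K)$.
\end{definition}

Our goal is Theorem \ref{thm-main}, which says that $h_{\g,\lambda}$ detects the unknot whenever $\lambda\neq0$. In this section, we show that $h_{\g,\lambda}$ takes finite values.

\begin{theorem}\label{thm-finite}
For all $\g$, $\lambda$ and $K$, the bigraded space $\overline{H}_{\g,\lambda}(K)$ is finite dimensional. So its Poincar\'e series is a Laurent polynomial, which specializes to the Reshetikhin-Turaev invariant of $K$ normalized to be $1$ on the unknot.
\end{theorem}

\begin{remark}
The complexes involved are unbounded in general. Already for the $3$-dimensional representation of $\mathfrak{sl}(2)$, the unreduced homology of the unknot is infinite dimensional \cite[Chapter 8]{Web1}. For $\mathfrak{sl}(2)$, Hogancamp \cite{Hog} obtained finite dimensional colored theories from a polynomial action on categorified projectors. Our argument is different. It imitates the way in which Lawrence's universal invariant \cite{Law} is read off by walking along the knot.
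\end{remark}

\subsection{The tensor product algebras}\label{subsec-review}
This subsection collects the results that we quote. From here on, we suppress grading shifts.

Let $Q_{ij}=1$ if $i\neq j$ are not adjacent. If they are adjacent, let
\[
Q_{ij}(u,v)=\pm\big(u^{-\alpha_i^\vee(\alpha_j)}-v^{-\alpha_j^\vee(\alpha_i)}\big),
\]
with signs such that $Q_{ij}(u,v)=Q_{ji}(v,u)$. Add to the black labels $i\in I$ the red labels $\rho_1,\dots,\rho_\ell$, and set
\begin{equation}\label{eq-red}
Q_{i\rho_k}(u)=u^{\lambda_k^i},\qquad Q_{\rho_k\rho_l}=1.
\end{equation}
Let $R$ be the Khovanov-Lauda-Rouquier (KLR) algebra \cite{KL,Rou} of these polynomials, restricted to diagrams in which each red label occurs once and only black strands carry dots. It has a basis $\{\psi_wy^a\}$, where $y^a$ is a monomial in the dots and $\psi_w$ is the diagram of an arbitrarily chosen reduced word for the permutation $w$.

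Denote by $1_\ula$ the sum of the crossingless idempotents with the red strands in the order of $\ula$. An idempotent is violated if its leftmost strand is black. Then $T=T^\ula$ is the quotient of $1_\ula R1_\ula$ by the ideal generated by the violated idempotents. Let $\sigma_k$ interchange the $k$th and $(k+1)$st entries of a sequence or of a tensor. The bimodule and the functor of a crossing are
\[
\bim_k=T^\ula\otimes 1_\ula R1_{\sigma_k\ula}\otimes T^{\sigma_k\ula},\qquad \BB_k=-\Lo\bim_k,
\]
where the first two products are over $1_\ula R1_\ula$ and $1_{\sigma_k\ula}R1_{\sigma_k\ula}$. We call this crossing positive. Turning diagrams upside down interchanges left and right modules. We write $\dot M$ for this mirror image of $M$.

The \emph{state} of a crossingless idempotent is $\xi=(\xi_1,\dots,\xi_\ell)\in Q_+^\ell$, where $\xi_k$ is the sum of the roots of the black strands lying after the $k$th red strand and before the next one. Denote by $e_\xi$ the sum of the idempotents of state $\xi$. We write $\xi\leq\eta$ if $\xi_1+\dots+\xi_k\leq\eta_1+\dots+\eta_k$ for all $k$, with equality for $k=\ell$. Suppose $\Omega=\Lambda\setminus\Lambda'$, where $\Lambda'\subset\Lambda$ are lower sets of states. Set $e_\Omega=\sum_{\xi\in\Omega}e_\xi$, $\bar T=T/(e_\xi\mid\xi\notin\Lambda)$ and
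\[
\Delta_\Omega=e_\Omega\bar T,\qquad \dot\Delta_\Omega=\bar Te_\Omega,\qquad T_\Omega=e_\Omega\bar Te_\Omega,\qquad T[\Omega]=\bar Te_\Omega\bar T.
\]
These depend only on $\Omega$. With $\Delta=\bigoplus_\xi\Delta_\xi$, define
\[
\St=-\otimes_{\bigoplus T_\xi}\Delta,\qquad \gr=-\Lo_T\dot\Delta .
\]
A standard module is the image under $\St$ of a projective module.

The following facts are from \cite[Chapters 3--8]{Web1}. For (W4), see also \cite{LW}. Facts (W1)--(W5) hold for semisimple $\g$ too.

\begin{enumerate}[(W1)]
\item Adding a black strand on the right gives exact biadjoint functors $F_i$, $E_i$, which define a categorical $\g$-action. The algebra $T$ is standardly stratified by the states, with $T_\xi=\bigotimes_kT^{\lambda_k}_{\xi_k}$. The functor $F_i\St$ has a natural filtration with subquotients $\St\,{}_kF_i$, $1\leq k\leq\ell$, where ${}_kF_i$ acts on the $k$th factor. The same is true for $E_i$. The algebra $T^\lambda_\nu$ is zero if $\lambda-\nu$ is not a weight of $V_\lambda$, and is a matrix algebra if $\lambda-\nu$ is an extremal weight.

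\item The complexified Grothendieck group of $T$ is $V_{\lambda_1}\otimes\dots\otimes V_{\lambda_\ell}$, and $\St$ induces the tensor product of classes. For a crossingless idempotent $e$, the class $v_e$ of $eT$ is found by reading $e$ from left to right: a red strand appends $v_{\lambda_k}$ and a black strand applies $F_i$. Moreover, $\dim Me=\langle[M],v_e\rangle$, where $\langle\,,\rangle$ is the product of the Shapovalov forms.

\item Cut $\ula$ into consecutive blocks, and let $T^\flat$ be the tensor product of the algebras of the blocks. Let $\Gamma$ be the set of states with a prescribed sum in each block. Then juxtaposition identifies the corresponding summand of $T^\flat$ with $T_\Gamma$, and $\Delta_\Gamma$ is projective over $T_\Gamma$. We write $\St^\flat=-\otimes_{T^\flat}\bigoplus_\Gamma\Delta_\Gamma$ for this partial standardization.

\item Let $f$ be the sum of the idempotents in which all black strands follow all red strands. Then $fTf=T^{\lambda_1+\dots+\lambda_\ell}$, and $M\mapsto Mf$ is fully faithful on projective modules. The module $fT\cong(Tf)^*$ is injective, and each standardly filtered module embeds in a sum of copies of it.

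\item $\bim_k$ is standardly filtered as a left and as a right module. The functor $-\otimes\bim_k$ commutes with the $E_i$ and $F_i$, compatibly with the KLR action. On the (ungraded) Grothendieck group, $\BB_k$ acts by $\sigma_k$.

\item There is a simple $T^{\lambda^*,\lambda}$-module $L$ supported on the single state $(\lambda+\lambda^*,0)$. Its class is $\g$-invariant. A cup to the right of all other strands acts by $M\mapsto\St^\flat(M\boxtimes L)$. The corresponding cap is the derived tensor product with the mirror image of this bimodule.
\end{enumerate}

We also use the general properties of standardly stratified algebras. (See \cite{CPS} and \cite[Section 2]{LW}.) All isomorphisms of functors below come from the corresponding complexes of bimodules.

\begin{enumerate}[(S1)]
\item $T_\Omega$ is standardly stratified by $\Omega$, and the construction is transitive in $\Omega$. The module $\Delta_\Omega$ is standardly filtered. The functor $-\Lo_{T_\Omega}\Delta_\Omega$ commutes with $\St$ and $\gr$, and $\gr(X\Lo_T\dot\Delta_\Omega)$ is the $\Omega$-part of $\gr X$.
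\item The bimodule $T[\Omega]$ is isomorphic to $\dot\Delta_\Omega\Lo_{T_\Omega}\Delta_\Omega$ and has a filtration with subquotients $T[\xi]$, $\xi\in\Omega$. For $\bar T$-modules, $\Tor^T=\Tor^{\bar T}$.
\item Standard modules are perfect, and $\gr\St\cong\mathrm{id}$. A bounded complex $X$ is a standardly filtered module if and only if $\gr X$ is a projective module in degree $0$. There is no higher $\Tor$ between standardly filtered right and left modules.
\end{enumerate}

\subsection{A plat formula}
Up to framing, the cut-open knot $K$ is a composition of $b$ cups, a braid on $\ell=2b+1$ strands and $b$ caps, with both open ends on the far left. After adding half twists, we may assume that the colors at both ends of the braid are $(\lambda,\lambda^*,\lambda,\dots,\lambda^*,\lambda)$. Here, the strands colored by $\lambda$ run forward and those colored by $\lambda^*$ run backward. A full twist of all $\ell$ strands changes only the framing. So we may also assume that the braid is positive, say $\sigma_{k_1}\cdots\sigma_{k_n}$. We fix such a presentation for the rest of the paper. Denote by $T_0,\dots,T_n$ the algebras of its successive levels.

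By (W6), the cups give the module $C=\St^\flat(\C\boxtimes L^{\boxtimes b})$. Therefore,
\begin{equation}\label{eq-plat}
\overline{H}_{\g,\lambda}(K)\cong H\big(C\Lo_{T_0}\bim_{k_1}\Lo_{T_1}\cdots\Lo_{T_{n-1}}\bim_{k_n}\Lo_{T_n}\dot C\big).
\end{equation}

\begin{lemma}\label{lemma-C}
Let $\gamma=(0,\lambda+\lambda^*,0,\dots,\lambda+\lambda^*,0)$. Then $C=Ce_\gamma$, and $C$ is the simple module of the matrix algebra $T_\gamma$.
\end{lemma}

\begin{proof}
Write $[C]=x\otimes[L]$, where $x=v_\lambda\otimes[L]^{\otimes(b-1)}$. Both $x$ and $[C]$ are killed by all $E_i$. So, if $Ce\neq0$, then $e$ ends with a red strand, and $v_e=F_{\mathbf i}(v_{e'}\otimes v_{\lambda^*})\otimes v_\lambda$ for a shorter idempotent $e'$ and a word $\mathbf i$. Moving $F_{\mathbf i}$ across the form gives
\[
\dim Ce=\langle x,v_{e'}\rangle\cdot\langle[L],F_{\mathbf i}v_{\lambda^*}\otimes v_\lambda\rangle .
\]
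By induction, $C$ is supported on $\gamma$ and has dimension $(\dim L)^b$. This is the dimension of the simple $T_\gamma$-module.
\end{proof}

\subsection{The local factors of the state sum}
For two strands colored by $\lambda$ and $\mu$, define
\[
\Theta=\Delta\Lo\bim_1\Lo\dot\Delta .
\]
This is a complex of $(T^\lambda\otimes T^\mu,T^\mu\otimes T^\lambda)$-bimodules. So one algebra acts at each of the four ends of the crossing. We use the same letter for the functor $\gr\BB_1\St$. By (W5) and (S3), $\Theta$ is perfect as a left module and as a right module.

\begin{lemma}\label{lemma-local}
Cut $\ula$ into the block $(\lambda_k,\lambda_{k+1})$ and singletons. Let $\bim^\flat$ be the exterior product of the crossing bimodule of this block with the identity bimodules of the singletons. Then $\BB_k\St^\flat\cong\St^\flat(-\Lo\bim^\flat)$. In particular, $\Delta\Lo\bim_k\Lo\dot\Delta$ is the exterior product of $\Theta$ with identity bimodules.
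\end{lemma}

\begin{proof}
Fix $\Gamma$ as in (W3), and let $\Lambda$ be the lower set it generates. We mark objects attached to $\sigma_k\ula$ by a prime. By (W5) and (S3), $Z=\Delta_\Gamma\Lo\bim_k$ is concentrated in degree $0$. Its class $\sigma_k[\Delta_\Gamma]$ involves only states in $\Gamma$. So, by (W2), $Ze_\eta=0$ for $\eta\notin\Lambda$.

If a diagram is violated within one block, then its juxtaposition with diagrams of the other blocks is violated or passes through a state outside $\Lambda$. Such a diagram is zero in $Z$, on whichever side of the red crossing this happens. Hence juxtaposition defines a bimodule map
\[
\bim^\flat\otimes_{T'_\Gamma}\Delta'_\Gamma\longrightarrow Z .
\]
Any permutation factors as $w=w_1w_2$ with lengths adding, where $w_1$ permutes strands within the blocks and $w_2$ does not cross two strands coming from one block. The red crossing belongs to $w_1$. So $\psi_{w_1}$ comes from $\bim^\flat$ and $\psi_{w_2}y^a\in T'$. This shows that the map is onto. Since $\bim^\flat$ is standardly filtered, the source equals the derived tensor product and has class $\sigma_k[\Delta_\Gamma]$. So the two sides have the same dimension, and the map is an isomorphism. The last statement follows from (S1).
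\end{proof}

For two strands, the mirror images of the filtrations in (W1) show that
\begin{equation}\label{eq-grF}
\gr F_iX\text{ is an extension of }{}_1F_i\gr X\text{ and }{}_2F_i\gr X,
\end{equation}
naturally in $X$, and likewise for $E_i$. Since $\gr\BB_1F_i\St\cong\gr F_i\BB_1\St$, we get
\begin{equation}\label{eq-four}
\big(\text{an extension of }\Theta\,{}_1F_i\text{ and }\Theta\,{}_2F_i\big)\cong\big(\text{an extension of }{}_1F_i\,\Theta\text{ and }{}_2F_i\,\Theta\big)
\end{equation}
as complexes of bimodules, and likewise for $E_i$.

\begin{lemma}\label{lemma-triangular}
Let $M$ and $N$ be projective modules over $T^\lambda_\alpha$ and $T^\mu_\beta$. Then $\Theta(M\boxtimes N)$ is supported on the states $(\beta-\nu,\alpha+\nu)$, $\nu\in Q_+$. Its part with $\nu=0$ is a projective module in degree $0$.
\end{lemma}

\begin{proof}
It suffices to treat $N=F_{\mathbf i}\C$, and we induct on the length of $\mathbf i$. The module $\St(M\boxtimes\C)$ is projective. So its image under $\BB_1$ is standardly filtered and has class $v_\mu\otimes[M]$. This settles the case $N=\C$.

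Assume the lemma for $N$ and all $M$, and apply \eqref{eq-four} to $M\boxtimes N$. On $\Theta(F_iM\boxtimes N)$ and ${}_2F_i\Theta(M\boxtimes N)$, the second entry of the state is at least $\alpha+\alpha_i$. On ${}_1F_i\Theta(M\boxtimes N)$, it is at least $\alpha$. So it is at least $\alpha$ on $\Theta(M\boxtimes F_iN)$. The parts of the last two complexes where this entry equals $\alpha$ are isomorphic, and ${}_1F_i$ preserves projective modules.
\end{proof}

We call a complex with two commuting algebra actions \emph{biperfect} if it is perfect over each of the two algebras separately. Recall that a thick subcategory is one closed under shifts, cones and direct summands.

\begin{lemma}\label{lemma-crossing}
Forget the action at any one end of $\Theta$. Let $A$ be the algebra at the other end of the same strand. Then $\Theta$ lies in the thick subcategory $\mathcal K$ generated by the complexes $A\otimes Y$, where $Y$ is a biperfect complex for the two ends of the other strand.
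\end{lemma}

\begin{proof}
The bimodules of $E_i$ and $F_i$ are projective on both sides. So $\mathcal K$ is stable under these functors at each of the three remaining ends.

Suppose we forget the incoming end colored by $\mu$. We must show that $\Theta(-\boxtimes N)\in\mathcal K$ for $N=T^\mu$. First take $N=\C$. By Lemma \ref{lemma-triangular}, the outgoing $T^\mu$ acts through $T^\mu_0=\C$. So $\Theta(-\boxtimes\C)=T^\mu_0\otimes Y$. This is a direct summand of $\Theta$, which is perfect on both sides. Hence $Y$ is biperfect. By \eqref{eq-four}, if the claim holds for $N$, then it holds for $F_iN$. So it holds for $T^\mu=\bigoplus_{\mathbf i}F_{\mathbf i}\C$.

Suppose we forget the incoming end colored by $\lambda$. Let $P$ be the simple projective $T^\lambda$-module of lowest weight. By Lemma \ref{lemma-triangular}, the outgoing $T^\lambda$ acts on $\Theta(P\boxtimes-)$ through the matrix algebra of the lowest weight. So $\Theta(P\boxtimes-)\cong Y\otimes P$, and $Y$ is biperfect as before. By the $E_i$ version of \eqref{eq-four}, all $\Theta(E_{\mathbf i}P\boxtimes-)$ lie in $\mathcal K$. Since $V_\lambda$ is irreducible, each simple module is sent by some $F_{\mathbf i}$ to a non-zero module of lowest weight. By adjunction, each indecomposable projective module is then a summand of some $E_{\mathbf i}P$. This proves the second case.

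The two outgoing ends are the incoming ends of the mirror image of $\Theta$, which is the complex $\Theta$ for the colors $(\mu,\lambda)$.
\end{proof}

\begin{lemma}\label{lemma-cup}
The complex $\gr L$ of $T^{\lambda^*}\otimes T^\lambda$-modules is biperfect.
\end{lemma}

\begin{proof}
By (S3), $\gr L$ has finite dimensional homology. Since $E_iL=0$, \eqref{eq-grF} shows that ${}_1E_i\gr L\cong{}_2E_i\gr L$ up to a shift. Denote by a subscript $0$ the part on which the second algebra acts through $T^\lambda_0$. Up to shifts of the summands, we have isomorphisms over the first algebra
\[
\gr L\cong\bigoplus_{\mathbf i}({}_2E_{\mathbf i}\gr L)_0\cong\bigoplus_{\mathbf i}{}_1E_{\mathbf i}(\gr L)_0 .
\]
The total weight of $L$ is $0$. So the first algebra acts on $(\gr L)_0$ through the matrix algebra of the lowest weight, and $(\gr L)_0$ is perfect. Hence $\gr L$ is perfect over the first algebra. The argument for the second algebra is the same.
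\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-finite}]
Insert the bimodule $T_t$ at each level of \eqref{eq-plat} and filter it by (S2). This exhibits the complex in \eqref{eq-plat} as a finite iterated extension of direct summands of
\[
X=(C\Lo\dot\Delta)\Lo(\Delta\Lo\bim_{k_1}\Lo\dot\Delta)\Lo\cdots\Lo(\Delta\Lo\dot C).
\]
So it suffices to show that $H(X)$ is finite dimensional.

By (S1) and Lemma \ref{lemma-local}, $X$ has the following description. Cut the diagram of $K$ into arcs: one for each open end, one for each cup or cap, and two for each crossing. Put the projective module $T^\lambda_0$ on each open end, $\gr L$ on each cup, its mirror image on each cap, and $\Theta$ on each crossing. Take the exterior product of all these complexes. At each cut point, an algebra $T^\lambda$ or $T^{\lambda^*}$ acts from both sides, and we contract these two actions by the bar complex. The contractions commute with each other and are exact. So, for any one factor, the complexes that can replace it and give finite dimensional homology form a thick subcategory.

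We remove the arcs one at a time, in their order along $K$. At each stage, every remaining arc either carries a biperfect complex of its own or shares a copy of $\Theta$ with another arc. Also, the first remaining arc has no action at its initial end. Let $A$ be the algebra at its terminal end. If this arc carries its own complex, then that complex is perfect over $A$, and we may replace it by $A$. If it shares a copy of $\Theta$, then, by Lemma \ref{lemma-crossing}, we may replace $\Theta$ by $A\otimes Y$. The other arc of the crossing then carries the biperfect complex $Y$. In both cases, contracting with the free module $A$ removes the arc and forgets the action at the initial end of the next arc.

Since $K$ is a knot, this process reaches every arc. What remains at the end is the one dimensional space on the last arc.
\end{proof}

\section{Color and Lie Algebra in the Reduced Webster Homology}\label{sec-rank}

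Section \ref{sec-finite} dealt with one pair $(\g,\lambda)$ at a time. We now compare different pairs by deforming the complex \eqref{eq-plat}. The diagram of $K$ stays fixed, so the invariance of the deformed complexes is never needed.

\subsection{Two rank inequalities}
Let $\tilde\g$ be the simply laced Lie algebra whose Dynkin diagram has vertices $(i,\zeta)$, where $i\in I$ and $\zeta^{r/d_i}=1$. Two vertices $(i,\zeta)$, $(j,\zeta')$ are adjacent if $i\neq j$ and $Q_{ij}(\zeta,\zeta')=0$. So $\tilde\g=\g$ if $\g$ is simply laced. For $\g$ of type $B_n$, $C_n$, $F_4$, $G_2$, the type of $\tilde\g$ is $D_{n+1}$, $A_{2n-1}$, $E_6$, $D_4$. The formulas $E_i=\sum_\zeta E_{(i,\zeta)}$ and $F_i=\sum_\zeta F_{(i,\zeta)}$ give the usual embedding $\g\subset\tilde\g$, under which $\omega_{(i,\zeta)}$ restricts to $\omega_i$.

\begin{theorem}\label{thm-split}
Let $\lambda'$ and $\mu$ be dominant weights of $\g$ and $\tilde\g$, and let $\lambda=\lambda'+\mu|_\g$. Then
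\[
h_{\g,\lambda}(K)\geq h_{\g,\lambda'}(K)\cdot h_{\tilde\g,\mu}(K).
\]
\end{theorem}

\begin{theorem}\label{thm-Levi}
Assume $\g$ is simply laced. Let $J\subset I$ be a connected subdiagram, $\g_J$ the corresponding simple subalgebra and $\lambda_J$ the restriction of $\lambda$. Then
\[
h_{\g,\lambda}(K)\geq h_{\g_J,\lambda_J}(K).
\]
\end{theorem}

\begin{remark}
Deformations of link homology go back to Lee \cite{Lee} and Gornik \cite{Gor}. For exterior powers in type A, Rose and Wedrich \cite{RW} decomposed the deformed homology, and Wedrich \cite{Wed} treated the reduced version. These results are the model for Theorem \ref{thm-Levi}. Theorem \ref{thm-split} is analogous to the exponential growth of colored HOMFLY-PT homology, which was predicted in \cite{GS} and proved as a lower bound in \cite{Wed}. Those proofs use type A foams. The isomorphism in Lemma \ref{lemma-flat} below is an instance of Webster's unfurling of KLR algebras \cite{Web3}.
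\end{remark}

\subsection{Deforming the red strands}
Let $S=\C[z_1,\dots,z_s]$, where $\deg z_t=2$. For each red strand $\rho$, choose a dominant weight $\lambda_{\rho,0}$ of $\g$ and dominant weights $\lambda_{\rho,1},\dots,\lambda_{\rho,s}$ of $\tilde\g$ whose restrictions to $\g$ add up to the color of $\rho$. Together they form a dominant weight $\hat\lambda_\rho$ of $\hat\g=\g\oplus\tilde\g^{\oplus s}$. Replace \eqref{eq-red} by the homogeneous polynomials
\[
Q_{i\rho}(u)=u^{\lambda_{\rho,0}^i}\prod_{t=1}^s\prod_\zeta\big(u-\zeta z_t^{d_i}\big)^{\lambda_{\rho,t}^{(i,\zeta)}}.
\]
This defines a graded $S$-algebra $\mathbf T$ and bimodules $\mathbf B_k$. Let $\|\xi\|$ be the number of pairs consisting of a black strand and a red strand to its right in the state $\xi$. Define
\[
\mathbf\Delta_\xi=e_\xi\big(\mathbf T/(e_\eta\mid\|\eta\|>\|\xi\|)\big),\qquad \mathbf T_\xi=\mathbf\Delta_\xi e_\xi .
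\]
The fibers of these four objects at the origin are $T$, $\bim_k$, $\Delta_\xi$ and $T_\xi$. We use a hat for the undeformed objects attached to $\hat\g$ and the weights $\hat\lambda_\rho$. Each vertex of the diagram of $\hat\g$ lies over a vertex in $I$. So we can speak of the lifts $\hat e$ of an idempotent $e$ and the lifts $\hat\xi$ of a state $\xi$.

\begin{lemma}\label{lemma-flat}
At a point where $z_1^r,\dots,z_s^r$ are distinct and non-zero, the fibers of $\mathbf T$, $\mathbf B_k$, $\mathbf\Delta_\xi$ and $\mathbf T_\xi$ are $\hat T$, $\hat\bim_k$, $\bigoplus\hat\Delta_{\hat\xi}$ and $\bigoplus\hat T_{\hat\xi}$. Here, $e$ corresponds to the sum of its lifts. Moreover, all four are free $S$-modules of finite rank.
\end{lemma}

\begin{proof}
By the graded Nakayama Lemma, all four are finitely generated over $S$. So their fibers are finite dimensional. We may therefore compute them after completing $R$ at maximal ideals of its central subring of symmetric polynomials in the dots.

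Recall that $R$ acts faithfully on a sum of polynomial rings \cite{KL,Rou}. A crossing of equal labels acts by a divided difference. A crossing of distinct labels acts by a transposition, multiplied by $Q$ in one of the two directions. After completion, the polynomial rings split into power series rings, and each black strand acquires a label $(i,c)$, where $c\in\C$ is the eigenvalue of its dot. For $c\neq c'$, the crossing of $(i,c)$ and $(i,c')$ is a transposition times a unit. So the completed algebra is generated by the power series on each summand, the divided differences for equal new labels, and the transpositions for distinct new labels, multiplied as above by the germ of $Q$. (The germ is taken to be $1$ for $(i,c)$ and $(i,c')$.) This algebra does not change if we multiply a germ by a unit or change the local coordinate of a label.

For $c\neq0$, use the coordinate $x=y^{r/d_i}-c^{r/d_i}$. If $Q_{ij}(c,c')=0$, then the germ of $Q_{ij}$ is a unit times $x-x'$. Otherwise, it is a unit. So the labels with $c=0$ form the diagram of $\g$, and those with a given non-zero value of $c^{r/d_i}$ form a copy of the diagram of $\tilde\g$. Consider the strands with $c^{r/d_i}\notin\{0,z_1^r,\dots,z_s^r\}$. The leftmost of these can be moved to the far left by invertible crossings. So idempotents containing such strands vanish in the quotient. For the other labels, the order of vanishing of $Q_{i\rho}$ is the corresponding coefficient of $\hat\lambda_\rho$. Thus we have identified the completed algebra with that of $\hat\g$, preserving the pattern of red and black strands in each idempotent. The first statement follows, since our four objects are defined using only these patterns.

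Embed $\g$ diagonally in $\hat\g$. The highest weight vector of $V_{\hat\lambda_\rho}$ generates a copy of the representation of $\g$ that colors $\rho$. The resulting embedding of tensor products preserves the Shapovalov forms, commutes with $\sigma_k$ and sends $v_e$ to $\sum v_{\hat e}$. By (W2) and (W5),
\[
\dim eTe'=\langle v_e,v_{e'}\rangle,\quad \dim e\bim_ke'=\langle\sigma_kv_e,v_{e'}\rangle,\quad \dim e\Delta_\xi e'=\langle(v_e)_\xi,v_{e'}\rangle,
\]
where, in the last formula, $e$ has state $\xi$ and $(v_e)_\xi$ is the component of $v_e$ in that state. The same formulas hold for $\hat\g$. So the generic fibers have the same dimensions as the fibers at the origin. A finitely generated graded $S$-module with this property is free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-split}]
Take $S=\C[z]$. Let $\hat\lambda=(\lambda',\mu)$, and set $\hat\lambda_\rho=\hat\lambda$ for forward strands and $\hat\lambda_\rho=\hat\lambda^*$ for backward strands. Note that $\hat\lambda^*$ restricts to $\lambda^*$.

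Denote by $T'$ and $T''$ the algebras of one level for $(\g,\lambda')$ and $(\tilde\g,\mu)$. A diagram for $\hat\g$ gives one diagram for $\g$ and one for $\tilde\g$ by erasing the other black strands. This respects the relations. So it defines maps
\[
\hat e_1\hat T\hat e_2\longrightarrow e_1'T'e_2'\otimes e_1''T''e_2'',
\]
and similar maps for $\hat\bim_k$. They are onto, since any two diagrams can be superimposed along their red strands. They are bijective by the dimension formulas above. So $\hat T$ is Morita equivalent to $T'\otimes T''$, and $\hat\bim_k$ corresponds to $\bim_k'\otimes\bim_k''$. Let $\hat C$ correspond to $C'\otimes C''$. Then the complex \eqref{eq-plat} formed from $\hat C$, $\hat T_t$ and $\hat\bim_k$ has homology of dimension $h_{\g,\lambda'}(K)\,h_{\tilde\g,\mu}(K)$.

Next, we deform the cups. The heights of $\hat\lambda+\hat\lambda^*$ and $\lambda+\lambda^*$ are equal. So the only lift of $\gamma$ with a non-zero algebra is the state $\hat\gamma$ that supports $\hat C$. By Lemmas \ref{lemma-C} and \ref{lemma-flat}, $\mathbf T_\gamma$ is free over $S$, with fiber $\End(C)$ at $z=0$ and fiber $\End(\hat C)$ at $z=1$. In particular, $C$ and $\hat C$ have the same dimension $m$. The surjection $\mathbf T_\gamma\to\mathbf T/(1-e_\gamma)$ is injective at $z=1$, because $\hat C$ is a module over the target. Since it is homogeneous and its source is free, it is an isomorphism. So $\mathbf T_\gamma$ is an $S$-free $\mathbf T$-module with fibers $C^{\oplus m}$ and $\hat C^{\oplus m}$.

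Now replace $C$, $\dot C$, $T_t$ and $\bim_k$ in \eqref{eq-plat} by $\mathbf T_\gamma$, $\mathbf T_\gamma$, $\mathbf T_t$ and $\mathbf B_k$, and compute each product by the bar complex over $S$. This gives a complex of graded free $S$-modules of finite rank in each homological degree. Its fiber at $z=0$ has homology of dimension $m^2h_{\g,\lambda}(K)$. Its fiber at $z=1$ has homology of dimension $m^2h_{\g,\lambda'}(K)\,h_{\tilde\g,\mu}(K)$. The rank of a homogeneous matrix at $z=0$ is at most its rank at $z=1$. The theorem follows.
\end{proof}

\subsection{Periodic homology of a chain of bimodules}
Theorem \ref{thm-Levi} requires a deformation of the differential. We use the formalism of mixed complexes \cite{Kas}.

\begin{definition}
A chain $\mathcal M=(M_0,A_1,M_1,\dots,A_l,M_l)$ consists of algebras $A_t$, a right $A_1$-module $M_0$, $(A_t,A_{t+1})$-bimodules $M_t$ and a left $A_l$-module $M_l$. These may be infinite dimensional. A potential is a central element $W$ of each $A_t$ such that $W$ kills $M_0$ and $M_l$, and the two actions of $W$ on every other $M_t$ agree.
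\end{definition}

Let $(B(\mathcal M),d)$ be the complex computing $M_0\Lo_{A_1}\cdots\Lo_{A_l}M_l$ by one bar construction for each $A_t$. On the $t$th bar, define
\[
\epsilon_t[a_1|\cdots|a_k]=\sum_{j=0}^k(-1)^j[a_1|\cdots|a_j|W|a_{j+1}|\cdots|a_k].
\]
Let $\epsilon=\sum_t\epsilon_t$, with the Koszul sign rule. Then $\epsilon^2=0$. Also, $d\epsilon_t+\epsilon_td$ is the action of $W$ on $M_{t-1}$ minus its action on $M_t$. These terms add up to $0$. So $(d+\epsilon)^2=0$, and we define the $\mathbb Z_2$-graded space
\[
\HP(\mathcal M)=H\Big(\prod_{k\geq0}B_k(\mathcal M),\,d+\epsilon\Big).
\]

\begin{lemma}\label{lemma-HP}
\begin{enumerate}
\item If $H(B(\mathcal M),d)$ is finite dimensional, then its dimension is at least $\dim\HP(\mathcal M)$. Equality holds if $W=0$ in every $A_t$.
\item A quasi-isomorphism that commutes with $\epsilon$ induces an isomorphism on $\HP$. In particular, if $\Tor^{A_t}_{>0}(M_{t-1},M_t)=0$, then we may replace $(M_{t-1},A_t,M_t)$ by $M_{t-1}\otimes_{A_t}M_t$.
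\item A short exact sequence in one entry $M_t$ gives a six-term exact sequence in $\HP$.
\item If some $A_t$ has a derivation $\partial$ with $\partial W=1$, then $\HP(\mathcal M)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a deformation retraction of $(B(\mathcal M),d)$ onto its homology. Both $\epsilon$ and the homotopy raise the degree. So the series in the Homological Perturbation Lemma converge in the product. This gives (1). Applying it to a mapping cone gives (2). Part (3) holds because $B(\mathcal M)$ is exact in each $M_t$.

For (4), define $\iota$ on the $t$th bar by
\[
\iota(x[a_1|\cdots|a_k])=x\,\partial(a_1)[a_2|\cdots|a_k],\qquad x\in M_{t-1},
\]
and by $0$ if $k=0$. The Leibniz rule gives $\iota d+d\iota=0$. In $\iota\epsilon+\epsilon\iota$, all terms cancel except the one in which $\partial$ is applied to the inserted $W$. So $\iota\epsilon+\epsilon\iota=1$, and $\iota$ is a contraction for $d+\epsilon$.
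\end{proof}

\subsection{Passing to a Levi subalgebra}
The next lemma lets us recognize a crossing bimodule without computing with diagrams.

\begin{lemma}\label{lemma-recognize}
Let $T=T^\ula$ and $T'=T^{\sigma_k\ula}$. Let $X$ be a finite dimensional $(T,T')$-bimodule such that
\begin{enumerate}[(i)]
\item $X$ is standardly filtered as a right module,
\item $[eX]=\sigma_kv_e$ for every crossingless idempotent $e$,
\item $-\otimes_TX$ commutes with the $E_i$, compatibly with the KLR action.
\end{enumerate}
Then $X\cong\bim_k$.
\end{lemma}

\begin{proof}
Let $U=fTf=fT'f$. For any module $M$, the $U$-module $Mf$ is the highest weight part of $\bigoplus_{\mathbf i}E_{\mathbf i}M$ with its KLR action. By (ii), the highest weight part of $X$ is $\C$. So (iii) gives an isomorphism $Xf\cong Tf$ of $(T,U)$-bimodules. Multiplication then defines a bimodule map
\[
X\longrightarrow\mathcal H=\Hom_U(T'f,Tf).
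\]
Its kernel is a submodule killed by $f$. By (i) and (W4), this kernel is $0$. By (W5), the same applies to $\bim_k$. So $X$ and $\bim_k$ are sub-bimodules of $\mathcal H$.

Let $e_0$ be the sum of the $e_\xi$ with $\xi_k=0$. Every diagram passes through such a state next to its red crossing. So $\bim_k=Te_0\bim_k$. For diagrams in $e_0\bim_k$, we can choose reduced words that start with the red crossing. This gives a surjection $e_0T'\to e_0\bim_k$, which is bijective by (W2) and (W5). So $e_0\bim_k$ is projective, and (W4) implies that $e_0\bim_k=e_0\mathcal H$. By (ii), $\dim e_0X=\dim e_0\bim_k$. So $e_0X=e_0\mathcal H$ too, and $\bim_k=Te_0X\subset X$. Finally, $\dim X=\dim\bim_k$ by (ii).
\end{proof}

In the rest of this section, $\g$ is simply laced and $J$ is as in Theorem \ref{thm-Levi}. For $\nu\in Q_+$, let $\delta(\nu)$ be the number of simple roots $\alpha_i$, $i\notin J$, in $\nu$, counted with multiplicity. For a red strand $\rho$ of the braid, set
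\[
m_\rho=\begin{cases}0&\text{if }\rho\text{ runs forward},\\ \delta(\lambda+\lambda^*)&\text{if }\rho\text{ runs backward}.\end{cases}
\]
Write $\xi_\rho$ for the entry of a state $\xi$ that follows $\rho$. At the level $t$, let $\Omega_t$ be the set of states with $\delta(\xi_\rho)=m_\rho$ for all $\rho$, and let $G_t=(T_t)_{\Omega_t}$. Note that $\gamma$ belongs to $\Omega_0$ and $\Omega_n$. Let $p$ be the sum of the dots on all black strands with labels outside $J$. This is a central element of $R$.

\begin{lemma}\label{lemma-Levi}
\begin{enumerate}
\item $G_t$ is Morita equivalent to the algebra $T^J_t$ of the same level for $(\g_J,\lambda_J)$, and $p=0$ in $G_t$. For $t=0,n$, the module $C$ corresponds to the cup module $C^J$.
\item $Y_t=\Delta_{\Omega_{t-1}}\Lo\bim_{k_t}\Lo\dot\Delta_{\Omega_t}$ is concentrated in degree $0$ and corresponds to the crossing bimodule $\bim^J_{k_t}$.
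\end{enumerate}
\end{lemma}

\begin{proof}
(1) We drop the index $t$. The weights allowed by $\Omega$ on a forward strand are the weights of $V_\lambda$ that differ from $\lambda$ by roots of $\g_J$. Their weight spaces form the $\g_J$-module $V_{\lambda_J}$. On a backward strand, we get the negatives of these weights and the dual module. In both cases, the $\g_J$-highest weight is extremal for $\g$, so its algebra is a matrix algebra.

Order the sequences $(\delta(\xi_\rho))$ by their partial sums. Let $\Lambda$ and $\Lambda'$ be the sets of states whose sequence is $\leq(m_\rho)$ and $<(m_\rho)$. Then $\Omega=\Lambda\setminus\Lambda'$. By the filtrations in (W1), the functors $E_j$, $F_j$, $j\in J$, preserve the Serre subcategories of modules supported on $\Lambda$ and on $\Lambda'$. So they act on the quotient, which is the category of $G$-modules. The stratification and the filtrations in (W1) pass to this quotient. It is therefore a tensor product categorification for $\g_J$ in the sense of \cite[Section 3.2]{LW}. Losev and Webster \cite[Theorem A]{LW} proved that any such category is strongly equivariantly equivalent, with its stratification, to the category of $T^J$-modules.

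This equivalence matches the two identifications of the Grothendieck group with the tensor product. Indeed, it fixes the highest weight vector and commutes with the diagonal $\g_J$ and with the Cartan subalgebra of each factor, hence with $\g_J^{\oplus\ell}$. By Lemma \ref{lemma-C}, $C$ and $C^J$ are the unique simple modules of corresponding states. So they correspond.

The element $p$ is nilpotent, so it kills the simple $G$-module of highest weight. It commutes with the $F_j$, $j\in J$. So it kills the module corresponding to $fT^J$. This module is faithful by (W4). Thus $p=0$ in $G$.

(2) Write $\Omega=\Omega_{t-1}$, $\Omega'=\Omega_t$ and $k=k_t$. The functors $-\otimes_G\Delta_\Omega$ and $-\otimes_T\dot\Delta_{\Omega'}$ are composites of the inclusion and quotient functors in (1) and their left adjoints. By biadjointness, they commute with $E_j$ and $F_j$, compatibly with the KLR action. We claim that
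\begin{equation}\label{eq-good}
\text{the }\Omega'\text{-part of }\gr\BB_k(X)\text{ is a projective module in degree }0
\end{equation}
for $X=\Delta_\Omega$. Note that \eqref{eq-good} passes to extensions and direct summands.

First assume $\ell=2$. Let $N$ be the simple projective module at the $\g_J$-highest weight allowed on the second strand. Every projective $T^J$-module is a summand of a sum of modules $F_{\mathbf j}\St(M\boxtimes\C)$. So, by (1), $\Delta_\Omega$ is a summand of a sum of modules $F_{\mathbf j}\St(M\boxtimes N)$, where $\mathbf j$ is a word in $J$ and $M$ is projective of an allowed weight. In Lemma \ref{lemma-triangular}, the state $(\beta-\nu,\alpha+\nu)$ lies in $\Omega'$ only if $\delta(\nu)=0$. By the choice of $N$, its algebra is then zero unless $\nu=0$. So $\St(M\boxtimes N)$ satisfies \eqref{eq-good}. By (W5) and \eqref{eq-grF}, so does $F_{\mathbf j}\St(M\boxtimes N)$.

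For general $\ell$, use the blocks of Lemma \ref{lemma-local}. By (S2) and (W3) for $T^J$, the module $\Delta_\Omega$ is filtered by summands of sums of the modules $\Delta_{\Omega\cap\Gamma}$. By (S1), $\Delta_{\Omega\cap\Gamma}$ is $\St^\flat$ applied to the exterior product of projective modules with a summand of the two-strand module $\Delta_\Omega$. So Lemma \ref{lemma-local} reduces the claim to the case $\ell=2$.

By \eqref{eq-good}, (S1) and (S3), $Y_t$ is a bimodule in degree $0$ that is standardly filtered on the right. On Grothendieck groups, it acts by the restriction of $\sigma_k$. So it satisfies the three conditions of Lemma \ref{lemma-recognize} for $\g_J$.
\end{proof}

Since $p$ is central and nilpotent, it kills the simple modules $C$ and $\dot C$. So it is a potential for the chain $(C,T_0,\bim_{k_1},\dots,T_n,\dot C)$. Given subquotients $N_t$ of the bimodules $T_t$, replace each entry $T_t$ of this chain by $(T_t,N_t,T_t)$. Denote the periodic homology of the result by $\HP(N_0,\dots,N_n)$.

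\begin{lemma}\label{lemma-vanish}
If $\xi^t\notin\Omega_t$ for some $t$, then $\HP(T_0[\xi^0],\dots,T_n[\xi^n])=0$.
\end{lemma}

\begin{proof}
By (S2) and Lemma \ref{lemma-HP}(2), we may replace each $T[\xi]$ by $(\dot\Delta_\xi,T_\xi,\Delta_\xi)$. Call the resulting chain $\mathcal M$. Let $S$ have one variable $z_\rho$ for each red strand of the braid. Deform by
\[
Q_{i\rho}(u)=(u-z_\rho)^{\lambda_\rho^i},
\]
where $\lambda_\rho$ is the color of $\rho$. By Lemma \ref{lemma-flat}, all algebras and bimodules in $\mathcal M$ deform to free $S$-modules.

Since $\g$ is simply laced, the relations among black strands are preserved when all dots are translated by the same amount. So sending each dot $y$ in the region following $\rho$ to $y-z_\rho$ defines a homomorphism
\begin{equation}\label{eq-trivial}
T_\xi\otimes S\longrightarrow\mathbf T_\xi .
\end{equation}
Here, the cyclotomic relations are preserved because, on the first black strand of a region, $(y-z_\rho)^{\lambda^i_\rho}$ is a double crossing with $\rho$. Both sides of \eqref{eq-trivial} are graded free, and the map is the identity at the origin. So it is an isomorphism.

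Let $\mathfrak a\subset S$ be generated by the variable of the initial open end and by $z_\rho-z_{\rho'}$ for the two strands of each cup. Let $\mathfrak b$ be generated by $z_\rho-z_{\rho'}$ for the two strands of each cap. We make $C\otimes S/\mathfrak a$ a $\mathbf T_0$-module. A dot inside the cup of $\rho$ acts by $y+z_\rho$, black crossings act as on $C$, and red-black crossings act by $0$. The black relations and the double crossing relations hold by translation. The triple relation with a red strand in the middle holds because, in $\gamma$, no red strand has black neighbors on both sides. Similarly, $\dot C\otimes S/\mathfrak b$ is a left $\mathbf T_n$-module. This completes a deformed chain $\widetilde{\mathcal M}$. Each cup or cap has one backward strand and contains $\delta(\lambda+\lambda^*)$ black strands with labels outside $J$. So
\[
W=p-\sum_\rho m_\rho z_\rho
\]
kills both end modules and is a potential for $\widetilde{\mathcal M}$.

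Since $K$ is a knot, the generators of $\mathfrak a$ and $\mathfrak b$ together form a basis of the linear forms in $S$. So $S/\mathfrak a\Lo_SS/\mathfrak b=\C$. All other entries of $\widetilde{\mathcal M}$ are $S$-free. Hence the bar complex of $\widetilde{\mathcal M}$ formed over $S$ still computes the derived tensor product, and it is equal to $B(\mathcal M)$. Thus the projection $B(\widetilde{\mathcal M})\to B(\mathcal M)$ is a quasi-isomorphism. It commutes with $\epsilon$. So $\HP(\mathcal M)\cong\HP(\widetilde{\mathcal M})$.

Under \eqref{eq-trivial}, $W$ corresponds to $p+\sum_\rho(\delta(\xi_\rho)-m_\rho)z_\rho$. For $\xi=\xi^t$, one of the coefficients is non-zero. So a multiple of some $\partial/\partial z_\rho$ is a derivation of $\mathbf T_{\xi^t}$ that sends $W$ to $1$. By Lemma \ref{lemma-HP}(4), $\HP(\widetilde{\mathcal M})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Levi}]
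By \eqref{eq-plat}, Theorem \ref{thm-finite} and Lemma \ref{lemma-HP},
\[
h_{\g,\lambda}(K)\geq\dim\HP(T_0,\dots,T_n).
\]
The bimodule $T_t$ has a three-step filtration whose middle subquotient is $T_t[\Omega_t]$. The other two subquotients are filtered by the $T_t[\xi]$, $\xi\notin\Omega_t$. So (S2), Lemma \ref{lemma-HP}(3) and Lemma \ref{lemma-vanish} give
\[
\HP(T_0,\dots,T_n)\cong\HP(T_0[\Omega_0],\dots,T_n[\Omega_n]).
\]
Using (S2), replace $T_t[\Omega_t]$ by $(\dot\Delta_{\Omega_t},G_t,\Delta_{\Omega_t})$. Then carry out all the tensor products over the algebras $T_t$. No higher $\Tor$ occurs. At the crossings, this follows from (S3) and Lemma \ref{lemma-Levi}(2). At the two ends, it follows from (S2), since $C$ is supported on $\gamma$. We arrive at the chain
\[
(C,G_0,Y_1,G_1,\dots,Y_n,G_n,\dot C).
\]
By Lemma \ref{lemma-Levi}, its potential is $0$ and its homology is $\overline{H}_{\g_J,\lambda_J}(K)$. So its periodic homology has dimension $h_{\g_J,\lambda_J}(K)$.
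\end{proof}

\section{Detecting the Unknot}

\subsection{A lower bound by the Khovanov homology}
Denote by $\kh(K)$ the dimension of the reduced Khovanov homology of $K$ over $\C$. For the defining representation of $\mathfrak{sl}(2)$, Webster \cite{Web2} identified his tangle functors with those given by Bar-Natan's cube of resolutions. On a cut-open knot, the dot on the open strand acts by $0$, since it has positive homological degree and $T^{\omega_1}$ is semisimple. So this cube is the reduced Khovanov complex, and
\begin{equation}\label{eq-kh}
h_{\mathfrak{sl}(2),\omega_1}(K)=\kh(K).
\end{equation}
Kronheimer and Mrowka \cite{KM} proved that $\kh(K)>1$ for every non-trivial knot. Since $\kh(K)$ is odd, it is then at least $3$.

\begin{theorem}\label{thm-main}
For every simple complex Lie algebra $\g$, every dominant weight $\lambda$ and every knot $K$,
\[
\kh(K)^{|\lambda|}\leq\dim\overline{H}_{\g,\lambda}(K)<\infty .
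\]
Thus, for each $\lambda\neq0$, $\overline{H}_{\g,\lambda}(K)$ is one dimensional if and only if $K$ is the unknot. For any other knot, its dimension is at least $3^{|\lambda|}$.
\end{theorem}

\begin{proof}
The finiteness is Theorem \ref{thm-finite}. For the lower bound, we induct on $|\lambda|$. If $\lambda=0$, then all the algebras are $\C$ and $h_{\g,0}(K)=1$. Otherwise, write $\lambda=\lambda'+\omega_i$ with $\lambda'$ dominant. Apply Theorem \ref{thm-split} with $\mu=\omega_{(i,1)}$. Then apply Theorem \ref{thm-Levi} to $\tilde\g$ and $J=\{(i,1)\}$. By \eqref{eq-kh}, this gives
\[
h_{\g,\lambda}(K)\geq h_{\g,\lambda'}(K)\cdot h_{\tilde\g,\omega_{(i,1)}}(K)\geq h_{\g,\lambda'}(K)\cdot\kh(K).
\]
The cut-open unknot gives the identity functor, so its reduced homology is $\C$. The remaining statements follow from the theorem of Kronheimer and Mrowka.
\end{proof}

\begin{remark}
Grigsby and Wehrli \cite{GrW} proved unknot detection for Khovanov's reduced categorification of the colored Jones polynomial, which is a different construction. For exterior powers in type A, one can combine \cite{KM} with \cite{Wed}. To our knowledge, no detection result was available for Webster's homology outside type A.
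\end{remark}

\subsection{The Kauffman homologies}
Gukov and Walcher \cite{GW} predicted finite dimensional $\mathfrak{so}(N)$ and $\mathfrak{sp}(2N)$ knot homologies, together with differentials relating Kauffman homology to HOMFLY-PT homology. Khovanov and Rozansky \cite{KR} proposed a construction for $\mathfrak{so}(2N)$. Wu \cite{Wu} obtained an $\mathfrak{so}(6)$ homology from the Jaeger Formula, and pointed to the need for categorifications beyond type A that can be applied in knot theory. We do not compare $\overline{H}$ with these two constructions. But the results above show that $\overline{H}$ itself has such applications for odd and even $N$ alike. Below, we omit $\lambda$ when it is the weight of the defining representation.

\begin{corollary}
For $N\geq3$, the homologies $\overline{H}_{\mathfrak{so}(2N-1)}$, $\overline{H}_{\mathfrak{so}(2N)}$ and $\overline{H}_{\mathfrak{sp}(2N)}$ are finite dimensional categorifications of the corresponding specializations of the Kauffman polynomial, up to normalization. Each of them detects the unknot. Moreover,
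\[
h_{\mathfrak{so}(2N-1)}(K)\geq h_{\mathfrak{so}(2N)}(K)\geq h_{\mathfrak{sl}(N)}(K),\qquad h_{\mathfrak{sp}(2N)}(K)\geq h_{\mathfrak{sl}(2N)}(K).
\]
\end{corollary}

\begin{proof}
The first two statements are cases of Theorems \ref{thm-finite} and \ref{thm-main}. The first and last inequalities are Theorem \ref{thm-split} with $\lambda'=0$. The middle one is Theorem \ref{thm-Levi} for the embedding $\mathfrak{sl}(N)\subset\mathfrak{so}(2N)$, which is the embedding behind the Jaeger Formula.
\end{proof}

If $\g$ is simply laced, then $\log h_{\g,k\lambda}(K)$ is superadditive in $k$ by Theorem \ref{thm-split}. So $\frac1k\log h_{\g,k\lambda}(K)$ has a limit in $[0,\infty]$. For $\lambda\neq0$, this limit vanishes only for the unknot.

\begin{question}
Is this limit always finite? If so, what does it measure about the complement of $K$?
\end{question}

\end{document}
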